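\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\baselineskip=14pt
\title{Asymptotic Completeness near the Solitary Waves of the Fermi-Pasta-Ulam Model in the KdV Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Small solitary waves of the Fermi-Pasta-Ulam (FPU) model are known to be asymptotically stable in norms which ignore what is left behind the wave. We prove convergence in the energy norm of the whole lattice: every nearby solution splits asymptotically into a solitary wave and an exact small solution of the FPU equations. Every small solution occurs, and adding a wave to it is a homeomorphism, so it plays the role of a B\"acklund transformation without any integrability. The perturbation need only have finite energy, which may be a fixed fraction of that of the wave, uniformly in the KdV limit.
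\end{abstract}

\section{Introduction}

Friesecke and Pego (\cite{FP1}, \cite{FP2}, \cite{FP3}, \cite{FP4}) founded the stability theory of solitary waves in the Fermi-Pasta-Ulam (FPU) chain
\[
\ddot q_j=V'(q_{j+1}-q_j)-V'(q_j-q_{j-1}),\qquad j\in\Z .
\]
After a change of the unit of time, the usual hypotheses on the potential, which we adopt, are
\begin{equation}\label{eq:V}
V\in C^4,\qquad V(0)=V'(0)=0,\qquad V''(0)=1,\qquad V'''(0)\ne0 .
\end{equation}
It is convenient to interlace velocities and strains into one function of $y\in\frac12\Z$ by setting $u(j)=\dot q_j$ and $u(j+\frac12)=q_{j+1}-q_j$. The equations of motion become
\begin{equation}\label{eq:FPU}
\dot u=JH'(u),\qquad H(u)=\sum_y h(u)(y),\qquad J=S-S^{-1},
\end{equation}
where $(Su)(y)=u(y+\frac12)$, and $h(u)$ equals $u^2/2$ at integer sites and $V(u)$ at the others. A \emph{solution} always means a solution of \eqref{eq:FPU} in the energy space $\ell^2$, whose norm is $\|\cdot\|$.

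For $c$ slightly larger than $1$ there is a solitary wave with even strain and velocity profiles \cite{FP1}. We write $U(c,x)\in\ell^2$ for this wave with its crest at $x\in\R$. Thus $U(c,x+ct)$ is a solution, and $\E(c)=H(U(c,x))$ does not depend on $x$. We study the wave whose speed $c_*$ is given by
\[
c_*^2=1+\eps^2/12 .
\]
Its height is of order $\eps^2$, its width of order $\eps^{-1}$ and its norm of order $\eps^{3/2}$. Constants implied by $\lesssim$ and $\approx$ depend only on $V$.

Let $\|w\|_{b,x}=\|e^{b(y-x)}w\|$, and let $\ell^2_b$ be the corresponding space. For $b>0$ the operator $J$ is invertible on $\ell^2_b$, with $(J^{-1}w)(y)=-\sum_{k\ge0}w(y+\frac12+k)$ and $\|J^{-1}\|\le1/b$. Put
\[
\xi=(\xi_1,\xi_2)=(\eps^{-5/2}\partial_xU,\ \eps^{1/2}\partial_cU),\qquad
\omega_x(w)=-\eps\ip{\xi(c_*,x)}{J^{-1}w}\in\R^2 .
\]
The condition $\omega_x(w)=0$ is symplectic orthogonality to the two neutral modes. Friesecke and Pego proved that such perturbations decay under the linearized flow. Hoffman and Wayne found a short proof, by comparison with the Toda lattice, which gives uniform constants.

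\begin{theorem}[Main estimate of \cite{HW}, restated]\label{th:HW}
Assume \eqref{eq:V}. There are $K,b>0$ and $\theta\in(0,\frac12]$, and for each small $\eps$ a weight $a_0\in[\theta\eps,(1-\theta)\eps]$, with the following property. If $x(t)=c_*t+\gamma$, if $\dot w=JH''(U(c_*,x(t)))w$ in $\ell^2_{a_0}$, and if $\omega_{x(s)}(w(s))=0$, then
\begin{equation}\label{eq:L}
\|w(t)\|_{a_0,x(t)}\le Ke^{-b\eps^3(t-s)}\|w(s)\|_{a_0,x(s)},\qquad t\ge s .
\end{equation}
\end{theorem}

\begin{remark}
The range of $a_0$ is implicit in \cite{HW}. It is forced by the rate in \eqref{eq:L}, since far from the wave the decay rate is $c_*a_0-2\sinh(a_0/2)$.
\end{remark}

By \cite{FP2}, the estimate \eqref{eq:L} implies that a perturbation which is small in both $\ell^2$ and $\ell^2_{a_0}$ stays small in $\ell^2$ and decays in the moving weighted norm, once speed and phase are adjusted. Mizumachi \cite{M09} removed the weight from the hypothesis, and obtained convergence to a solitary wave on a half line $y\ge\sigma t$ with $\sigma>1$. He later treated trains of waves \cite{M13}. There are theorems of the same kind for Toda solitons \cite{MP} and for high-energy waves in singular potentials \cite{HM}, and a recent linear theorem in two dimensions \cite{Y}. All of these nonlinear results give only a bound on what the wave leaves behind. They do not identify that part of the solution, nor do they say which asymptotic states can occur.

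In this note we answer both questions. The part left behind is not in general a linear wave, since it may contain smaller solitary waves. We therefore compare it with a small solution of the nonlinear equation itself.

Fix $a=\theta\eps/2$ and a small constant $\delta>0$. An \emph{incoming representation} of a solution $u$ on a time interval is a splitting
\begin{equation}\label{eq:rep}
u(t)=U(c(t),x(t))+z(t)+w(t)
\end{equation}
in which $c$ and $x$ are continuous, $z$ is itself a solution, and at all times in the interval
\begin{equation}\label{eq:size}
\omega_{x}(w)=0,\qquad \|z\|+\|w\|+\|w\|_{a,x}+\eps^{-1/2}|c-c_*|\le\delta\eps^{3/2}.
\end{equation}
The interval is $\R$ unless we say otherwise. The reflection $(y,t)\mapsto(-y,-t)$ preserves \eqref{eq:FPU} and sends $U(c,x)$ to $U(c,-x)$. We call the reflection of an incoming representation an \emph{outgoing representation}. So $z$ agrees with $u$, up to exponentially small terms, ahead of the wave in the incoming case and behind it in the outgoing case. Finally, call $g\in\ell^2$ \emph{localized} if $\sum_{y>L}g(y)^2=O(L^{-2\alpha})$ as $L\to\infty$ for some $\alpha>\frac12$.

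\begin{theorem}\label{th:main}
Assume \eqref{eq:V}. There are positive constants $\eps_0,\delta,\delta_0,\delta_1,C$, depending only on $V$, such that the following holds for $0<\eps<\eps_0$ with some $\nu\approx\eps^2$.
\begin{enumerate}
\item[(i)] Let $u(0)=U(c_*,x_0)+v_0$ with $\|v_0\|<\delta_0\eps^{3/2}$. Then $u$ is global and has exactly one outgoing representation. Both $c(t)$ and $\dot x(t)$ tend to a limit $c_+$ as $t\to\infty$,
\[
H(u)=\E(c_+)+H(z),\qquad
\sup_t\big(\|z\|+\|w\|+\eps^{-1/2}|c-c_*|\big)\le C\|v_0\|,
\]
and for $t\ge0$
\begin{equation}\label{eq:main}
\|u(t)-U(c_+,x(t))-z(t)\|^2\le C\sum_y\min\{1,e^{2a(y-x_0-\nu t)}\}\,v_0(y)^2 .
\end{equation}
In particular the left side tends to zero.

\item[(ii)] Let $\|z_0\|<\delta_1\eps^{3/2}$, $|c_0-c_*|<\delta_1\eps^2$ and $x_0\in\R$. Exactly one solution $u$ has an outgoing representation with $(z,c,x)(0)=(z_0,c_0,x_0)$. The map $\B(z_0,c_0,x_0)=u(0)$ is a homeomorphism onto an open subset of $\ell^2$. This subset consists of data as in (i), and contains all those with $\|v_0\|\le C^{-1}\delta_1\eps^{3/2}$.

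\item[(iii)] If $v_0$ in (i) or $z_0$ in (ii) is localized, then $\gamma_+=\lim_{t\to\infty}(x(t)-c_+t)$ exists,
\begin{equation}\label{eq:scatter}
\lim_{t\to\infty}\|u(t)-U(c_+,c_+t+\gamma_+)-z(t)\|=0,
\end{equation}
and no other outgoing representation has the same $(z,c_+,\gamma_+)$. Every triple with $z(0)$ localized, $\|z(0)\|<\delta_1\eps^{3/2}$, $|c_+-c_*|<\delta_1\eps^2$ and $\gamma_+\in\R$ comes from an outgoing representation satisfying \eqref{eq:scatter}. If $v_0\in\ell^2_a$ in (i), the norm in \eqref{eq:scatter} is at most $Ce^{-a\nu t}\|v_0\|_{a,x_0}$ for $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The last assertion gives decay at a rate $a\nu\approx\eps^3$ in the unweighted norm, where \cite{FP2} and \cite{HW} give only a bound. The radius $\eps^{3/2}$ in (i) is of optimal order, as $v_0=-U(c_*,x_0)$ shows. One cannot replace $z$ by a solution of $\dot z=Jz$: such solutions tend to zero in $\ell^\infty$, while by (ii) we may take for $z$ a second, much smaller, solitary wave.
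\end{remark}

\begin{remark}
Representations are invariant under time translation, so $u(t)=\B(z(t),c(t),x(t))$ whenever the right side is defined. Thus $\B$ adds a solitary wave to a small solution and carries it along with the flow, as a B\"acklund transformation does in an integrable system. The linearization of the Toda B\"acklund transformation is the basis of \cite{MP}, and hence of \cite{HW}.
\end{remark}

The closest results that we know concern generalized KdV equations whose nonlinearity is of high enough degree that the radiation is asymptotically linear. For these C\^ote \cite{Cote} constructed solutions with prescribed asymptotics, and Tao \cite{Tao} and Koch and Marzuola \cite{KM} proved scattering near the quartic soliton. For the FPU model, pure multi-soliton states, without radiation, were constructed in \cite{HW09} and \cite{M11}.

The proof rests on three ideas, none of which involves dispersive decay.
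\begin{enumerate}
\item Only a finite amount of energy can cross the path of a supersonic wave. With \eqref{eq:L}, this shows that the wave acts on the rest of the lattice as a localized force which is square integrable in time. This step, including the splitting \eqref{eq:rep} started at a finite time, is due to Mizumachi \cite{M09}, \cite{M13}, and goes back to the weighted estimates of \cite{PW} and the monotonicity formula of \cite{MM}.
\item When that force is removed by solving backward from $t=\infty$, the errors travel ahead of the wave, where asymptotically there is no energy. So we never need to know whether small solutions are stable in $\ell^2$. (Passing to the limit in backward solutions is a familiar device; see \cite{Martel}.)
\item Two solutions with the same $z$ can differ only through the two neutral modes. This follows from an argument of Lyapunov--Perron type.
\end{enumerate}

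We begin with the dependence of the waves on $\eps$. Let $a_1=(1-\theta/2)\eps$, so that $a\le a_0$, $2a\le a_1$ and $a_1-a_0\approx\eps$.

\begin{lemma}\label{lem:profile}
If $\eps$ and $\eps^{-2}|c-c_*|$ are small, then $U$ is $C^2$ in $(c,x)$ and
\begin{gather}
|\partial_x^k\partial_c^lU(c,x)(y)|\lesssim\eps^{2+k-2l}e^{-a_1|y-x|}\quad(k+l\le2),\qquad \E'(c)\approx\eps,\label{eq:profile}\\
\|U(c_*,x)-U(c_*,x')\|\gtrsim\eps^{3/2}\min\{1,\eps|x-x'|\}.\label{eq:sep}
\end{gather}
\end{lemma}

\begin{proof}
We run the argument of \cite{FP1} in a weighted space. Let $A$ be the average over a centered interval of length one. The strain and velocity profiles satisfy $c^2r=A^2V'(r)$ and $p=-c^{-1}AV'(r)$. With $c^2=1+\lambda\eps^2/12$ and $r(y)=\eps^2\phi(\eps y)$, the first equation reads
\[
\phi=\Gamma_{\eps,\lambda}N_\eps(\phi),\qquad N_\eps(\phi)=\eps^{-4}\big(V'(\eps^2\phi)-\eps^2\phi\big).
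\]
Here $\Gamma_{\eps,\lambda}$ multiplies $e^{kX}$ by $\eps^2\hat A^2/(c^2-\hat A^2)$, where $\hat A=\sinh(\eps k/2)/(\eps k/2)$.

Let $|\mathrm{Re}\,k|\le1-\theta/2$, let $\lambda$ lie in a small complex disc about $1$, and let $\eta>0$ be small. If $|\eps k|\le\eta$, then $c^2-\hat A^2=\frac{\eps^2}{12}(\lambda-k^2(1+O(\eta^2)))$. If $|\eps k|\ge\eta$ and $\eps$ is small, then $c^2-\hat A^2$ is bounded away from zero and $|\hat A|\lesssim|\eps k|^{-1}$. Hence the symbol is $O((1+|k|^2)^{-1})$ and tends uniformly to $12/(\lambda-k^2)$ as $\eps\to0$. By Cauchy's formula the corresponding statements hold for its $\lambda$-derivatives.

Let $E^n$ be the space of even functions with $\cosh((1-\theta/2)X)\phi\in H^n(\R)$. Since $V\in C^4$, the maps $N_\eps$ converge to $\frac12V'''(0)\phi^2$ in $C^2$ on bounded subsets of $E^1$. The limiting equation $\lambda\phi-\phi''=6V'''(0)\phi^2$ has the solution
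\[
\phi_\lambda=\frac{\lambda}{4V'''(0)}\sech^2(\sqrt\lambda X/2),
\]
which is nondegenerate among even functions. The implicit function theorem gives a branch, that of \cite{FP1}, converging to $\phi_\lambda$ in $E^1$ with two $\lambda$-derivatives. The bound on the symbol improves this to convergence in $E^3$, and so in weighted $C^2$. This gives the pointwise bounds, and \eqref{eq:sep} follows by comparing sums with integrals. Averaging over $x$ gives $\E=\int(p^2/2+V(r))$. Hence $\eps^{-3}\E\to\lambda^{3/2}\int\phi_1^2$ in $C^1$, and $\E'\approx\eps$.
\end{proof}

In particular $|\xi|\lesssim\eps^{1/2}e^{-a_1|y-x|}$. For either weight $b\in\{a,a_0\}$ we get
\[
\|\xi\|_{b,x}\lesssim1,\qquad |\omega_x(w)|+\eps^{-1}|(\partial_x\omega_x)(w)|\lesssim\|w\|_{b,x}.
\]
Write $U_*=U(c_*,x)$ and $\xi^*=\xi(c_*,x)$. The wave satisfies $c\,\partial_xU=JH'(U)$, so the matrix with columns $\omega_x(\xi_1^*),\omega_x(\xi_2^*)$ has upper left entry $0$ and off-diagonal entries $\pm\E'(c_*)/(c_*\eps)$. We call it the Gram matrix. It is uniformly bounded and uniformly invertible. Differentiating the equation of the wave also gives
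\begin{equation}\label{eq:neutral}
c\,\partial_x\xi_1=JH''(U)\xi_1,\qquad c\,\partial_x\xi_2=JH''(U)\xi_2-\eps^3\xi_1 .
\end{equation}

Next we collect the estimates which do not involve the wave. Let $\sigma=(1+c_*)/2$ and
\[
e_x=e^{a(y-x)},\qquad s_x=\sech a(y-x),\qquad m_x=1-\tanh a(y-x).
\]
We abbreviate $\|w\|_{a,x(t)}$ to $\|w\|_a$. The norm $\tn g=\|g\|+\eps^{-1}\|Jg\|$ satisfies $\|g\|_\infty\lesssim\eps^{1/2}\tn g$. We call $v$ \emph{small} if $\|v\|\lesssim\delta\eps^{3/2}$. For such $v$ we have $h(v)\approx v^2$, so a solution which is small at one time is global and has comparable norm at all times. The energy behind $x$ is
\[
\Theta(v,x)=\sum_y m_x\,h(v).
\]
For $t\ge t_0$ and a scalar function $g$ we write
\[
[g]^2=\eps^3\int_{t_0}^te^{-\beta(t-s)}g(s)^2\,ds .
\]
Here $\beta$ is any number in $[0,\beta_0\eps^3]$. The constants $\beta_0$ and $\delta$ will be taken small, and no implied constant depends on $\delta$.

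\begin{lemma}\label{lem:free}
Let $x(t)$ be a $C^1$ function with $\dot x\ge\sigma$.
\begin{enumerate}
\item[(a)] Let $f$ be continuous with values in $\ell^2_a$ and let $w(t_0)\in\ell^2_a$. If $\dot w=Jw+Jf$, then
\begin{equation}\label{eq:free}
\|w(t)\|_a^2+[\tn{e_xw}]^2\lesssim e^{-\beta(t-t_0)}\|w(t_0)\|_a^2+[\eps^{-2}\|f\|_a]^2 .
\end{equation}
The same holds for $w=v-z$ if $z$ is a small solution, $v$ is small, and $\dot v=JH'(v)+Jf$.
\item[(b)] If $z$ is a small solution, then $\frac{d}{dt}\Theta(z,x)\gtrsim\eps^3\tn{s_xz}^2$.
\item[(c)] If $v$ and $w$ are small, then $\|w\|^2\lesssim|H(v+w)-H(v)|+\Theta(v,x)+\|w\|_a^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $|\cos k|\le1-\frac12\sin^2k$ gives $|\ip{Sg}g|\le\|g\|^2-\frac18\|Jg\|^2$. Since $a\le\eps/4$, we have $a\sigma-2\sinh(a/2)\gtrsim\eps^3$. Therefore
\[
Q(g):=a\sigma\|g\|^2+2\sinh(a/2)\ip{Sg}g\gtrsim\eps^3\tn g^2 .
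\]
In (a), the identity $e_xJe_x^{-1}=e^{-a/2}S-e^{a/2}S^{-1}$ and a summation by parts give
\[
\tfrac12\tfrac{d}{dt}\|w\|_a^2\le-Q(e_xw)+C\eps\tn{e_xw}\,\|f\|_a ,
\]
and \eqref{eq:free} follows. The difference $w=v-z$ solves a linear equation with bounded coefficients, so it stays in $\ell^2_a$. It solves the free equation with $f$ replaced by $f+H'(v)-H'(z)-w$, and the extra term is absorbed because
\[
\|H'(v)-H'(z)-w\|_a\lesssim(\|v\|+\|z\|)\|e_xw\|_\infty\lesssim\delta\eps^2\tn{e_xw}.
\]

For (b) we use $m_x-Sm_x=\sinh(a/2)\,s_x\,Ss_x$ to compute
\begin{align*}
\tfrac{d}{dt}\Theta(z,x)&=a\dot x\sum s_x^2h(z)+\sinh(a/2)\ip{S(s_xH'(z))}{s_xH'(z)}\\
&\ge\tfrac12Q(s_xz)-C\eps\|z\|\,\|s_xz\|_\infty\|s_xz\| .
\end{align*}
The last term is $O(\delta\eps^3\tn{s_xz}^2)$.

For (c), convexity near zero gives $H(v+w)-H(v)\ge\ip{H'(v)}w+\frac14\|w\|^2$. Since $2/m_x=1+e_x^2$, the Cauchy--Schwarz inequality gives $|\ip{H'(v)}w|\lesssim\Theta(v,x)^{1/2}(\|w\|+\|w\|_a)$.
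\end{proof}

Theorem \ref{th:HW} enters only through the next lemma.

\begin{lemma}\label{lem:linear}
Suppose that $|\dot x-c_*|\lesssim\delta\eps^2$ and that $\dot w=JH''(U_*)w+Jf$ in $\ell^2_a$. Then \eqref{eq:free} holds with $[|\omega_x(w)|]^2$ added to the right side.
\end{lemma}

\begin{proof}
First let $\dot x=c_*$ and $\beta=0$. Write $w=w_1+w_2$, where $\dot w_1=Jw_1+Jf$ and $w_1(t_0)=w(t_0)$. Then $w_1$ obeys \eqref{eq:free}. The other part vanishes at $t_0$ and solves
\[
\dot w_2=JH''(U_*)w_2+g,\qquad g=J(H''(U_*)-1)w_1 ,
\]
with $\|g\|_{a_0,x}\lesssim\eps^3\tn{e_xw_1}$ by \eqref{eq:profile}. Let $\Pi$ be the projection onto the span of $\xi_1^*,\xi_2^*$ along $\ker\omega_x$. It is uniformly bounded on $\ell^2_{a_0}$, and by \eqref{eq:neutral} the linearized flow preserves its range and its kernel. Duhamel's formula, \eqref{eq:L} and Young's inequality give
\[
[\|(1-\Pi)w_2\|_{a_0,x}]\lesssim[\tn{e_xw_1}].
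\]
Moreover $\|\Pi w_2\|_{a_0,x}\lesssim|\omega_x(w)|+\|w_1\|_a$. Since
\[
\eps^{-2}\|(H''(U_*)-1)w\|_a\lesssim\|w_1\|_a+\|w_2\|_{a_0,x},
\]
the claim follows from \eqref{eq:free} applied to $w$ with the force $f+(H''(U_*)-1)w$.

For a general path, take $x(t)/c_*$ as the time variable. This replaces $f$ by $(c_*/\dot x)f+(c_*/\dot x-1)H''(U_*)w$. The new term has norm $O(\delta\eps^2\|w\|_a)$ and is absorbed. For $\beta>0$, apply the result to $e^{\beta t/2}w$. This adds to $f$ the term $\frac\beta2J^{-1}w$, of norm $O(\beta_0\eps^2\|w\|_a)$, which is absorbed as well.
\end{proof}

We now fix $\beta_0$ and set $\nu=\min\{(c_*-1)/4,\ \beta_0\eps^3/(4a)\}$. For an incoming representation we write
\[
v=z+w,\quad Z=\tn{s_xz},\quad W=\tn{e_xw},\quad \rho=\|s_xz\|+\|w\|_a,\quad \Theta(t)=\Theta(z(t),x(t)).
\]

\begin{proposition}\label{prop:rep}
In an incoming representation on any interval, $c$ and $x$ are $C^1$. With $\mu=(\eps^{5/2}(\dot x-c),\ \eps^{-1/2}\dot c)$ we have
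\begin{gather}
|\mu|\lesssim\eps^3(\|s_xz\|+\delta\|w\|_a),\qquad |\dot x-c_*|\lesssim\delta\eps^2,\label{eq:mu}\\
\|w(t)\|_a^2+[W]^2\lesssim e^{-\beta(t-t_0)}\|w(t_0)\|_a^2+[Z]^2,\label{eq:w}\\
\big|\tfrac{d}{dt}H(v)\big|\lesssim\eps^3(Z^2+W^2),\qquad |H(u)-\E(c)-H(v)|\lesssim\eps^{3/2}\rho .\label{eq:energy}
\end{gather}
\end{proposition}

\begin{proof}
The difference $u-z$ solves a linear equation with bounded coefficients, so it is $C^1$ in $\ell^2_a$. The Jacobian of $\omega_x(U(c,x)+z-u)$ with respect to $(\eps^{5/2}x,\eps^{-1/2}c)$ is the Gram matrix plus $O(\delta)$. So $c$ and $x$ are $C^1$ by the implicit function theorem. With $U=U(c,x)$ and $M=\mu\cdot\xi(c,x)$,
\begin{equation}\label{eq:weq}
\begin{gathered}
\dot w=JH''(U_*)w+Jf-M,\\
f=H'(U+z+w)-H'(U)-H'(z)-H''(U_*)w .
\end{gathered}
\end{equation}
At each site $|f|\lesssim|U||z|+(|z|+|w|+|U-U_*|)|w|$. Hence
\[
\|f\|_a\lesssim\eps^2(Z+\delta W),\qquad |\ip{\xi^*}f|\lesssim\eps^2(\|s_xz\|+\delta\|w\|_a).
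\]
Differentiating $\omega_x(w)=0$ and using \eqref{eq:neutral}, we obtain the modulation equations
\begin{equation}\label{eq:mod}
\omega_x(M)=\eps\ip{\xi^*}{(\dot x/c_*-1)H''(U_*)w-f}.
\end{equation}
Since $\dot x=c+\eps^{-5/2}\mu_1$, this is a linear system for $\mu$ whose matrix is again the Gram matrix plus $O(\delta)$. This proves \eqref{eq:mu}. It follows that $\|f-J^{-1}M\|_a\lesssim\eps^2(Z+\delta W)$, and Lemma \ref{lem:linear} gives \eqref{eq:w}.

The whole remainder $v$ satisfies
\begin{equation}\label{eq:veq}
\dot v=JH'(v)+Jg-M,\qquad g=H'(U+v)-H'(U)-H'(v),
\end{equation}
where $|g|\lesssim|U||v|$ and $|M|\lesssim\eps^{7/2}\rho\,e^{-a_1|y-x|}$. Thus
\begin{equation}\label{eq:Hv}
\tfrac{d}{dt}H(v)=-\ip{JH'(v)}g-\ip{H'(v)}M .
\end{equation}
The first bound in \eqref{eq:energy} follows because $|JH'(v)|\lesssim|Jv|$ and $|U|\lesssim\eps^2s_x^2$. The second follows from $|h(U+v)-h(U)-h(v)|\lesssim|U||v|$.
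\end{proof}

By \eqref{eq:mu} we may assume $\dot x\ge\sigma+\nu$. For any such path on $[t,0]$ and any small solution $z$, Lemma \ref{lem:free}(b) along the line of speed $\sigma$ through $(x(t),t)$ gives
\begin{equation}\label{eq:tail}
\Theta(z(t),x(t))\le\Theta(z(0),x(t)-\sigma t)\le\Theta(z(0),x(0)+\nu t).
\end{equation}
The right side tends to zero as $t\to-\infty$.

\begin{corollary}\label{cor:forward}
Let $z$ be a solution and let $u(T)=U(c_T,x_T)+z(T)$. Suppose that $\eps^{-3/2}\|z(T)\|$ and $\eps^{-2}|c_T-c_*|$ are sufficiently small compared with $\delta$. Then $u$ has an incoming representation on $[T,\infty)$ with this $z$ and with $(c,x,w)(T)=(c_T,x_T,0)$. It depends continuously on $(c_T,x_T)$ at each time, and
\begin{gather}
\|w(t)\|^2+\|w(t)\|_a^2+\eps^3\int_T^t(Z^2+W^2)\lesssim\Theta(t)\lesssim\|z(T)\|^2,\label{eq:fw1}\\
\eps|c(t)-c_T|\lesssim\Theta(t)+\eps^{3/2}(\rho(t)+\rho(T))\lesssim\eps^{3/2}\|z(T)\| .\label{eq:fw2}
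\end{gather}
\end{corollary}

\begin{proof}
The implicit function theorem continues the representation as long as the inequality in \eqref{eq:size} is strict. While it exists, \eqref{eq:w} with $\beta=0$ and Lemma \ref{lem:free}(b) bound the second and third terms of \eqref{eq:fw1}. Since $H(v(T))=H(z)$, \eqref{eq:energy} gives $|H(v(t))-H(z)|\lesssim\Theta(t)$, and Lemma \ref{lem:free}(c) bounds $\|w\|$. The second part of \eqref{eq:energy} and $\E'\approx\eps$ give \eqref{eq:fw2}. These bounds keep \eqref{eq:size} strict. Continuous dependence holds because \eqref{eq:weq} and \eqref{eq:mod} form a locally Lipschitz differential equation for $(c,x,w)$ in $\R^2\times(\ell^2\cap\ell^2_a)$.
\end{proof}

\begin{corollary}\label{cor:limit}
In any incoming representation on $\R$, both $c$ and $\dot x$ tend to a limit $c_-$ as $t\to-\infty$, and
\begin{equation}\label{eq:limit}
\rho(t)^2+\eps^3\int_{-\infty}^t(Z^2+W^2)\lesssim\Theta(t),\qquad
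|c-c_-|+|\dot x-c_-|\lesssim\eps^{-1}\Theta+\eps^{1/2}\rho\lesssim(\eps\Theta)^{1/2}.
\end{equation}
If $\|w(t)\|\to0$ as $t\to-\infty$, then $H(u)=\E(c_-)+H(z)$.
\end{corollary}

\begin{proof}
Let $t_0\to-\infty$ in \eqref{eq:w} with $\beta>0$. This gives $\|w(t)\|_a^2\lesssim\Theta(t)$, which tends to zero by \eqref{eq:tail}. We can then do the same with $\beta=0$. By \eqref{eq:energy}, $H(v(t))$ lies within $O(\Theta(t))$ of a limit. The remaining claims follow from \eqref{eq:energy} and \eqref{eq:mu}.
\end{proof}

We will construct representations on $\R$ by compactness. Consider a sequence of incoming representations on intervals that exhaust $\R$, with $x_n(0)$ bounded. The functions $c_n$, $x_n$ and the values of $u_n$, $z_n$ at each site are uniformly Lipschitz in $t$, so a subsequence of them converges locally uniformly. The limits $u,z$ are bounded in $\ell^2$ and satisfy \eqref{eq:FPU} at each site, so they are solutions. The conditions \eqref{eq:size} persist by weak convergence. Thus the limit, which we call a \emph{sitewise limit}, is an incoming representation on $\R$.

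From now on we prove the reflected form of Theorem \ref{th:main}, which concerns incoming representations and $t\to-\infty$.

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Let $R(t)=\Theta(v_0,x_0+\nu t)$ for $t\le0$. This is comparable to the reflection of the right side of \eqref{eq:main}. Since $\partial_xm_x\le2am_x$, we have $R(s)\le e^{2a\nu(s-t)}R(t)$ for $s\ge t$.

The reflection of Corollary \ref{cor:forward} gives an outgoing representation
\[
u=U(\bar c,\bar x)+\bar z+\bar w\quad\text{on }(-\infty,0],\qquad \bar z(0)=v_0,\quad \bar w(0)=0 .
\]
We mark its quantities with bars; the weight in $\bar W$ and $\bar\rho$ is $e^{-a(y-\bar x)}$. By \eqref{eq:tail} and Lemma \ref{lem:free}(b),
\[
\eps^3\int_{-\infty}^t\bar Z^2\lesssim\Theta(\bar z(t),\bar x(t))\le R(t).
\]
Take $\beta=\beta_0\eps^3\ge4a\nu$ in the reflection of \eqref{eq:w} and integrate by parts. This gives
\[
\|\bar w(t)\|_{-a,\bar x}^2\lesssim\eps^3\int_t^0e^{-\beta(s-t)}\bar Z^2\,ds
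\lesssim e^{\beta t}R(0)+\beta\int_t^0e^{-\beta(s-t)}R(s)\,ds\lesssim R(t).
\]
The same estimate with $\beta=0$, run backward from time $t$, bounds $\eps^3\int_{-\infty}^t\bar W^2$ by a multiple of $R(t)$. Hence for $T\le t\le0$
\begin{equation}\label{eq:vbar}
\Theta(\bar v(t),\bar x(t))+|H(\bar v(t))-H(\bar v(T))|+\eps^3\int_{-\infty}^t\bar\rho^2\lesssim R(t).
\end{equation}

The forces in \eqref{eq:veq} decay on both sides of the wave. So we may measure them in the opposite weight, and write $\dot{\bar v}=JH'(\bar v)+JF$ with $F=\bar g-J^{-1}\bar M$ and $\|F\|_{a,\bar x}\lesssim\eps^2\bar\rho$. Let $z^T$ be the solution with $z^T(T)=\bar v(T)$. Its norm is $O(\|v_0\|)$. Lemma \ref{lem:free}(a) and \eqref{eq:vbar} give $\|z^T-\bar v\|_{a,\bar x}^2\lesssim R(t)$ on $[T,0]$. Since $H(z^T)=H(\bar v(T))$, Lemma \ref{lem:free}(c) with base point $\bar v(t)$ now yields the unweighted bound
\begin{equation}\label{eq:shadow}
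\|z^T(t)-\bar v(t)\|^2\lesssim R(t),\qquad T\le t\le0,
\end{equation}
uniformly in $T$.

Corollary \ref{cor:forward}, started from $(\bar c(T),\bar x(T))$, gives an incoming representation $u=U(c^T,x^T)+z^T+w^T$ on $[T,\infty)$. By \eqref{eq:sep} we have $\eps|x^T-\bar x|\le1$ on $[T,0]$. So \eqref{eq:fw1}, \eqref{eq:vbar} and \eqref{eq:shadow} give $\|w^T\|^2\lesssim\Theta(z^T,x^T)\lesssim R$ there. A sitewise limit as $T\to-\infty$ is an incoming representation of $u$ on $\R$. By Fatou's lemma it satisfies the bound by $C\|v_0\|$ in the statement, as well as
\begin{equation}\label{eq:rate}
\|w(t)\|^2+\Theta(t)\lesssim R(t),\qquad t\le0 .
\end{equation}
Since $\|\partial_cU\|\lesssim\eps^{-1/2}$, Corollary \ref{cor:limit} gives \eqref{eq:main} and the energy identity.

For uniqueness, let $\Delta$ denote the difference between two incoming representations of $u$. By \eqref{eq:sep}, $d=\eps|\Delta x|+\eps^{-2}|\Delta c|\lesssim\delta$. So $\Delta z=-\Delta U-\Delta w$ is bounded in $\|\cdot\|_{a,x_1(t)}$, uniformly in $t$. Lemma \ref{lem:free}(a) with $f=0$, $\beta>0$ and $t_0\to-\infty$ gives $\Delta z=0$. Then, by the invertibility of the Gram matrix,
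\[
\eps^{3/2}d\lesssim|\omega_{x_1}(\Delta U)|=|(\omega_{x_1}-\omega_{x_2})(w_2)|\lesssim\delta\eps^{3/2}d ,
\]
so $d=0$.
\end{proof}

For the other two parts we must compare two different solutions which share the same $z$.

\begin{lemma}\label{lem:diff}
Consider two incoming representations with the same $z$, on an interval where $d=\eps|\Delta x|+\eps^{-2}|\Delta c|\le1$. Center the weights at $x_1$ and let $\rho=\rho_1+\rho_2$. Then
\begin{gather}
|\Delta\mu|\lesssim\eps^3(\delta\|\Delta w\|_a+\rho d),\label{eq:dmu}\\
\|\Delta w(t)\|_a^2+[\|\Delta w\|_a]^2\lesssim e^{-\beta(t-t_0)}\|\Delta w(t_0)\|_a^2+[\rho d]^2 .\label{eq:dw}
\end{gather}
\end{lemma}

\begin{proof}
The weights centered at $x_1$ and $x_2$ are comparable. By \eqref{eq:profile},
\[
|\Delta U|+|\Delta U_*|+\eps^{3/2}(|\Delta\xi|+|\Delta\xi^*|)\lesssim\eps^2d\,e^{-a_1|y-x_1|}.
\]
From the formula for $f$ in \eqref{eq:weq},
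\[
|\Delta f|\lesssim\big(|z|+|w_1|+|w_2|+|U_1-U_{*,1}|\big)|\Delta w|+(|z|+|w_2|)(|\Delta U|+|\Delta U_*|).
\]
As in Proposition \ref{prop:rep}, this gives
\[
\|\Delta f\|_a\lesssim\eps^2(\delta\tn{e_{x_1}\Delta w}+\rho d),\qquad
|\Delta\ip{\xi^*}f|\lesssim\eps^2(\delta\|\Delta w\|_a+\rho d).
\]
Regard \eqref{eq:mod} as a linear system for $\mu$. The two right sides differ by $O(\eps^3(\delta\|\Delta w\|_a+\rho d))$. The two matrices differ by $O(d+\eps^{-3/2}\|\Delta w\|_a)$, and the solutions are $O(\eps^3\rho)$, with $\rho\lesssim\delta\eps^{3/2}$. This proves \eqref{eq:dmu}, and the same bound for $\|\Delta M\|_a$.

Now $\Delta w=w_1-w_2$ solves the equation of Lemma \ref{lem:linear} along $x_1$ with the force $\Delta f+(\Delta H''(U_*))w_2-J^{-1}\Delta M$. This force obeys the bound just given for $\|\Delta f\|_a$. Finally $|\omega_{x_1}(\Delta w)|=|(\omega_{x_1}-\omega_{x_2})(w_2)|\lesssim\rho d$. So Lemma \ref{lem:linear} gives \eqref{eq:dw}.
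\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
\emph{Existence.} Let $z$ be the solution with $z(0)=z_0$, and let $T<0$. Corollary \ref{cor:forward} defines a continuous map $(c_T,x_T)\mapsto(c(0),x(0))$ with
\[
|c(0)-c_T|\le C\eps^{1/2}\|z_0\|,\qquad |x(0)-x_T|\le2c_*|T| .
\]
Hence $(c_T,x_T)\mapsto(c_0+c_T-c(0),\,x_0+x_T-x(0))$ maps the rectangle with center $(c_0,x_0)$ and these half-widths into itself. At a Brouwer fixed point, $(c(0),x(0))=(c_0,x_0)$. A sitewise limit as $T\to-\infty$ is the required representation. By \eqref{eq:fw1} it satisfies $\|u(0)-U(c_*,x_0)\|\lesssim\delta_1\eps^{3/2}$, so (i) applies to $u$ if $\delta_1$ is small compared with $\delta_0$.

\emph{Uniqueness.} Take two representations with the same $z$ and with $d(0)=0$, and suppose that $d\le1$ on $[t_0,0]$. Let $\beta=\beta_0\eps^3$ and
\[
D_1=\sup_{[t_0,0]}e^{\beta t/4}d(t),\qquad D_2=\eps^{-3/2}\sup_{[t_0,0]}e^{\beta t/4}\|\Delta w(t)\|_a .
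\]
Integrating $\dot c=\eps^{1/2}\mu_2$ and $\dot x=c+\eps^{-5/2}\mu_1$ backward from $0$ gives
\[
\eps^{3/2}d(t)\lesssim\int_t^0\big(1+\eps^3(s-t)\big)|\Delta\mu(s)|\,ds .
\]
So $D_1\lesssim\delta(D_1+D_2)$ by \eqref{eq:dmu}. On the other hand \eqref{eq:dw} and \eqref{eq:size} give $D_2\lesssim\delta e^{\beta t_0/4}+\delta D_1$. Therefore $D_1+D_2\lesssim\delta e^{\beta t_0/4}$. In particular $d(t_0)\le\frac12$, so by continuity $d\le1$ on all of $(-\infty,0]$. Letting $t_0\to-\infty$ gives $\Delta w(0)=0$. The two solutions thus coincide, and by (i) so do their representations.

\emph{Continuity.} Consider a sequence of representations for which either the data $(z_n,c_n,x_n)(0)$ converge in the domain of $\B$, or $u_n(0)$ converges in the open set of data allowed in (i). By compactness and the two uniqueness statements, the sequence converges sitewise to the representation belonging to the limiting data. By \eqref{eq:tail} in the first case and \eqref{eq:rate} in the second, $\Theta_n(t)\to0$ as $t\to-\infty$ uniformly in $n$. So \eqref{eq:limit} shows that $c_{-,n}\to c_-$, that is,
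\[
H(u_n)-H(z_n)\to H(u)-H(z).
\]
Sitewise convergence and the decay of $U$ give $H(u_n)-H(v_n(0))\to H(u)-H(v(0))$. One of the sequences $z_n(0)$, $v_n(0)$ converges in norm by assumption, so the energies of both converge to the energies of their limits. Their energy densities are nonnegative and converge at each site, hence in $\ell^1$ by Scheff\'e's lemma. So both sequences converge in $\ell^2$.

Thus $\B$ is continuous, and so is the map $u(0)\mapsto(z,c,x)(0)$ defined by (i), which is a left inverse of $\B$. The image of $\B$ is the preimage of its domain under this map, so it is open. The last claim follows from the bounds in (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
Suppose first that $v_0\in\ell^2_{-a}$, which is the reflected hypothesis of the last assertion. Then $R(t)\lesssim e^{2a\nu t}\|v_0\|_{-a,x_0}^2$. Since $a\nu\approx\eps^3$, \eqref{eq:limit} and \eqref{eq:rate} show that $\gamma_-=\lim_{t\to-\infty}(x-c_-t)$ exists and that
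\[
\eps^{5/2}|x(t)-c_-t-\gamma_-|\lesssim e^{a\nu t}\|v_0\|_{-a,x_0}.
\]
Together with \eqref{eq:main} and $\|\partial_xU\|\lesssim\eps^{5/2}$, this gives the exponential estimate. In the rest of the proof $C$ may depend on $\eps$ and on the data.

\emph{The phase.} For localized data, \eqref{eq:rate} or \eqref{eq:tail} gives $\Theta(t)\le C|t|^{-2\alpha}$. By \eqref{eq:limit} and the Cauchy--Schwarz inequality on dyadic intervals,
\begin{equation}\label{eq:int}
\rho(t)^2+\int_{-\infty}^t\rho^2\le C|t|^{-2\alpha},\qquad
\int_{-\infty}^t(\rho+\Theta)\le C|t|^{1/2-\alpha}\qquad(t\le-1).
\end{equation}
So $\dot x-c_-$ is integrable at $-\infty$, the phase $\gamma_-$ exists, and \eqref{eq:scatter} follows from (i).

\emph{Uniqueness.} Suppose a second representation has the same $(z,c_-,\gamma_-)$. Then $d(t)\to0$ as $t\to-\infty$, so \eqref{eq:int} holds for it too. Take $T$ so negative that $D=\sup_{t\le T}d\le1$, and put $\Lambda=\|\Delta w\|_a+\rho d$. By \eqref{eq:dw} with $\beta=0$ and $t_0\to-\infty$, for $t\le T$,
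\[
\Lambda(t)^2+\int_{-\infty}^t\Lambda^2\le CD^2|t|^{-2\alpha},\qquad\text{and so}\qquad
\int_{-\infty}^t\Lambda\le CD|t|^{1/2-\alpha}.
\]
To estimate $\Delta c$ we use $G=H(u)-H(v)$, which tends to $\E(c_-)$ for both representations. We have $G=\E(c)+\sum(h(U+v)-h(U)-h(v))$, whence $|\Delta G-\Delta\E(c)|\le C\Lambda$. Next, $|\Delta g|\le C(|U_1||\Delta w|+|\Delta U||v_2|)$, and $|\Delta M|\le C\Lambda e^{-a_1|y-x_1|}$ by \eqref{eq:dmu}. So \eqref{eq:Hv} gives $|\Delta\dot G|\le C\rho\Lambda$. Consequently
\[
|\Delta c|+|\Delta\dot x|\le C\Lambda+C\int_{-\infty}^t\rho\Lambda\le C\Lambda+CD|t|^{-2\alpha}.
\]
Integrating the bound on $\Delta\dot x$ from $-\infty$, we find $D\le C|T|^{1/2-\alpha}D$ with $C$ independent of $T$. For large $|T|$ this forces $D=0$, and then $\Delta w=0$ for $t\le T$. The two solutions, and hence their representations, coincide.

\emph{Existence.} Given $(z,c_-,\gamma_-)$, let $X(t)=c_-t+\gamma_-$. By \eqref{eq:tail}, $\Theta(z(t),X(t))\le C|t|^{-2\alpha}$. By Lemma \ref{lem:free}(b) and the dyadic argument, $\|s_{X(t)}z(t)\|$ is integrable at $-\infty$. Hence $|T|\,\|s_{X(T)}z(T)\|\to0$ along a sequence $T\to-\infty$. For these $T$ apply Corollary \ref{cor:forward} with $(c_T,x_T)=(c_-,X(T))$; note that $\rho(T)=\|s_{X(T)}z(T)\|$. As long as $|x-X|\le1$ and $t\le-1$, we have $\Theta(t)\le C|t|^{-2\alpha}$, and \eqref{eq:mu}, \eqref{eq:fw1} and \eqref{eq:fw2} give
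\[
|x(t)-X(t)|\le C|t|^{1/2-\alpha}+C|T|\rho(T).
\]
By continuity this holds on $[T,T_1]$, with $T_1$ independent of $T$. In particular $x(0)$ stays bounded. A sitewise limit has $x(t)-X(t)\to0$ and $\|w(t)\|^2\lesssim\Theta(t)\to0$ as $t\to-\infty$. By Corollary \ref{cor:limit} its limiting speed is $c_-$, and \eqref{eq:scatter} follows.
\end{proof}

The argument which led to \eqref{eq:shadow} uses very little about the wave, and it applies equally to several waves. The hypotheses below are of the form established in \cite{M13} for perturbations of well separated trains of small solitary waves, ordered by speed.

\begin{corollary}\label{cor:trains}
Let $c_*<c_1<\dots<c_N$ be speeds of solitary waves and let $x_i(t)/t\to c_i$. Suppose that a solution $u$ satisfies, as $t\to\infty$,
\[
\limsup\|u(t)\|_{\ell^2(y\le c_*t)}<\delta_0\eps^{3/2},\qquad
\Big\|u(t)-\sum_iU(c_i,x_i(t))\Big\|_{\ell^2(y\ge c_*t)}\to0 .
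\]
Then there is a small solution $z$ with $\|u(t)-\sum_iU(c_i,x_i(t))-z(t)\|\to0$.
\end{corollary}

\begin{proof}
Reflect, so that $t\to-\infty$. Let $x(t)=c't$ with $c_*<c'<c_1$, and put $v=\chi(y-x(t))u$, where $\chi$ increases smoothly from $0$ to $1$ on $[0,1]$. Then $v$ is eventually small, $u-v$ differs from the sum of the waves by $o(1)$ in $\ell^2$, and
\[
\Theta(v,x)\to0,\qquad H(v)\to H(u)-\sum_i\E(c_i).
\]
The error $\dot v-JH'(v)$ is supported in $|y-x|\le2$ and tends to zero, so it equals $JF$ with $\|F\|_a\to0$. Let $z^T$ be the solution with $z^T(T)=v(T)$. Lemma \ref{lem:free}(a) with $\beta>0$, followed by Lemma \ref{lem:free}(c), shows that $\sup_{T\le t}\|z^T(t)-v(t)\|\to0$ as $t\to-\infty$. Take for $z$ a sitewise limit of the $z^T$.
\end{proof}

\begin{remark}
The KdV limit and the condition $V'''(0)\ne0$ were used only in Theorem \ref{th:HW} and Lemma \ref{lem:profile}. Consider instead a $C^2$ family of even solitary waves near a fixed speed $c_*>1$, of any amplitude. Suppose that $\E'(c_*)>0$, that \eqref{eq:L} holds for some weight $a_0>0$, and that the pointwise bounds in \eqref{eq:profile} hold for some $a_1>a_0$, all with $\eps=1$. Then \eqref{eq:sep} holds by compactness. Choose $a\le\min\{a_0,a_1/2\}$ with $2\sinh(a/2)<a\sigma$. The proof above then gives Theorem \ref{th:main} with $\eps=1$ and constants depending on the wave. By \cite{MP}, this covers Toda solitons of every size.
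\end{remark}

\begin{remark}
We do not determine the long-time behavior of the small solution $z$ itself. Theorem \ref{th:main} reduces the dynamics near a solitary wave to the dynamics near zero, and part (ii) shows that every behavior of small solutions also occurs behind a solitary wave.
\end{remark}

\end{document}
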